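\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{enumerate}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\md}{\mathfrak{m}_d}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[Sets which omit one distance]{On sets which omit one distance and the chromatic number of Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Furstenberg, Katznelson and Weiss, a measurable subset of $\R^d$ with positive upper density realises every large distance when $d\geq2$. We ask how dense a set must be in order to realise every distance without exception, and prove that density $(1+\sqrt2-o(1))^{-d}$ is sufficient. In high dimensions this improves on the conjectured bound $2^{-d}$ by an exponential factor. We first show that a set which omits one distance almost omits an interval of distances whose length does not depend on $d$. Gaussian hypercontractivity and optimal transport then allow us to treat the set as if it were a union of well-separated blocks. Combining this result with a weak-* compactness argument and a random construction, we show that the chromatic number of $\R^d$, with no measurability assumption, lies between $(2.414\ldots-o(1))^d$ and $(2.598\ldots+o(1))^d$. The corresponding constants in the bounds of Raigorodskii and of Larman and Rogers are $1.239\ldots$ and $3$.

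Key words and phrases: Euclidean Ramsey theory, distance-avoiding sets, chromatic number of space, hypercontractivity. MSC Primary 05D10, 52C10, Secondary 05C15, 42B10, 60E15.
\end{abstract}
\maketitle

\section{Introduction and main results}

Throughout this article $d\geq2$, Lebesgue measure in any dimension is written $m$, and $|\cdot|$ is the Euclidean norm. The \emph{upper Banach density} of a measurable set $A\subseteq\R^d$ is
\[d^*(A):=\limsup_{L\to\infty}\sup_{x\in\R^d}\frac{m(A\cap(x+[0,L]^d))}{L^d}.\]
We say that $A$ \emph{omits} the distance $r$ if $|x-y|\neq r$ for all $x,y\in A$. Our starting point is the following theorem. It was first proved in \cite{FKW} for planar sets of positive upper density, and other proofs were given in \cite{Bour,FM}.

\begin{theorem}[Furstenberg--Katznelson--Weiss]\label{fkw}
If $A\subseteq\R^d$ is measurable and $d^*(A)>0$, then the set of distances omitted by $A$ is bounded.
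\end{theorem}

I. D. Morris \cite{Mor} showed that Theorem \ref{fkw} follows from the ergodic theorem together with the weak-* continuity of the integral which counts unit distances in a bounded region. That argument does not say how many distances can be omitted, or at what density omitted distances disappear altogether. Both questions are governed by the number
\[\md:=\sup\{d^*(A)\colon A\subseteq\R^d\text{ is measurable and omits the distance }1\}.\]
(The supremum is unchanged if $A$ is required to be periodic, so the choice of notion of density is immaterial.) For the second question this is clear by scaling. For the first it is a theorem of B. Bukh \cite{Bukh}:

\begin{theorem}[Bukh]\label{bukh}
Fix $d\geq 2$ and $k\geq1$. The supremum of the densities of measurable subsets of $\R^d$ which omit all of the distances $r_1<\cdots<r_k$ converges to $\md^k$ as all of the ratios $r_{i+1}/r_i$ tend to infinity.
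\end{theorem}

The number $\md$ is closely related to the \emph{chromatic number} $\chi(\R^d)$, the least number of sets omitting the distance $1$, measurable or not, which are needed to cover $\R^d$. D. Larman and C. Rogers \cite{LR} proved in 1972 that both $1/\md$ and $\chi(\R^d)$ are at most $(3+o(1))^d$. P. Frankl and R. Wilson \cite{FW} showed that both are at least $(1.207\ldots-o(1))^d$, and A. Raigorodskii \cite{Rai} raised this constant to $1.239\ldots$. For $1/\md$ it was raised further to $1.268\ldots$ by C. Bachoc, A. Passuello and A. Thiery \cite{BPT}. These are the best published constants known to us; for recent work on the polynomial method see \cite{AKKR}.

Two well-known conjectures predict more. G. Kalai's double cap conjecture (see \cite{Kal}, and \cite{IGPBF} for recent work) implies the constant $\sqrt2$. A conjecture of Bachoc and S. Robins, recorded in \cite{BBMP} for arbitrary norms, asserts that $\md\leq2^{-d}$. In the plane the strict inequality $\mathfrak{m}_2<1/4$ was conjectured by P. Erd\H{o}s and proved in \cite{ACMVZ}. In general dimension T. Keleti, M. Matolcsi, F. de Oliveira Filho and I. Ruzsa \cite{KMOR} obtained the bound $2^{-d}$ for sets with \emph{block structure}, that is, for unions of pieces such that distances within a piece are less than $1$ and distances between different pieces exceed $1$.

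Our main theorem needs no structural hypothesis, and its constant exceeds $2$.

\begin{theorem}\label{main}
Let $1<\kappa<1+\sqrt2$. Then $\md\leq\kappa^{-d}$ for all sufficiently large $d$. Equivalently, for such $d$ every measurable set $A\subseteq\R^d$ with $d^*(A)>\kappa^{-d}$ realises every positive distance.
\end{theorem}

Two further results turn this into a two-sided estimate for the chromatic number. The first removes measurability, even for the chromatic number $\chi(\Q^d)$ of rational space.

\begin{proposition}\label{transfer}
If $d\geq5$ then $\chi(\Q^d)\geq1/\md$.
\end{proposition}

Transference from arbitrary colourings to measurable sets was carried out for the plane in \cite{OAI}, and has been developed further in \cite{Dav,KKV,LS}. We claim no novelty for Proposition \ref{transfer}. For completeness we give a short proof, which combines the weak-* argument of \cite{Mor} with an estimate of \'A. Magyar \cite{Mag}. The second result is a construction. Like that of Larman and Rogers it uses separated convex cells, but the cells are cut more economically.

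\begin{proposition}\label{construct}
There is an absolute constant $K$ such that $\R^d$ can be covered by at most $K(d\log d)(3\sqrt3/2)^d$ open sets each of which omits the distance $1$.
\end{proposition}

These three statements together give the following.

\begin{theorem}\label{chrom}
As $d\to\infty$,
\[\left(1+\sqrt2-o(1)\right)^d\leq\frac1\md\leq\chi(\Q^d)\leq\chi(\R^d)\leq\left(\frac{3\sqrt3}{2}+o(1)\right)^d.\]
\end{theorem}

The constants $2.414\ldots$ and $2.598\ldots$ differ by less than eight per cent. We do not determine the exact rate of growth, and we have not tried to make the error term in the lower bound explicit.

Returning to Theorem \ref{fkw}, we obtain the largest possible number of exceptional scales to about the same accuracy.

\begin{corollary}\label{scales}
Let $1<\kappa<1+\sqrt2$ and let $d$ be sufficiently large. For every $k\geq1$ there exists $R>1$ such that if $A\subseteq\R^d$ is measurable and $d^*(A)\geq\kappa^{-kd}$, then the distances omitted by $A$ can be covered by $k-1$ intervals of the form $[r/R,Rr]$. If instead $\kappa>3\sqrt3/2$ and $d$ is sufficiently large, then this conclusion fails for every $k$.
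\end{corollary}

Indeed, in the first case $\md^k<\kappa^{-kd}$. By Theorem \ref{bukh} there is then an $R$ such that $A$ cannot omit $k$ distances whose consecutive ratios exceed $R$, and we centre the intervals at a maximal family of omitted distances with this separation. In the second case $\md^k>\kappa^{-kd}$, and Theorem \ref{bukh} supplies sets which omit $k$ distances with arbitrarily large ratios.

\section{Probabilistic formulation and technical results}

We write $B(x,r)$ for the closed ball with centre $x$ and radius $r$, and $\omega_d$ for the volume of the unit ball in $\R^d$. By Stirling's formula,
\begin{equation}\label{stirling}\omega_d^{1/d}=(1+o(1))\sqrt{2\pi e/d}.\end{equation}
Two points are called \emph{near} if their distance is at most $1$, and \emph{far} otherwise.

The constant $1+\sqrt2$ is easy to explain when $A$ has block structure. By the isodiametric inequality each block $C$ has at most the volume of a ball of radius $1/2$, so the Brunn--Minkowski inequality gives
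\[m\left(C+B(0,1/\sqrt2)\right)\geq(1+\sqrt2)^dm(C).\]
Points of $B(0,1/\sqrt2)$ which are pairwise far have pairwise negative inner products, so there are at most $d+1$ of them. The enlarged blocks therefore cover no point more than $d+1$ times, and $d^*(A)\leq(d+1)(1+\sqrt2)^{-d}$. This is the argument of \cite{KMOR} combined with the idea behind H. Blichfeldt's bound for sphere packings \cite{Bli}.

For a general set which omits the distance $1$, nearness is not transitive and there are no blocks. We replace them by means of three results. The first says that omitting one distance forces a gap of constant width, up to an error with any prescribed exponential rate of decay. It is akin to the forbidden intersection theorem of Frankl and R\"odl \cite{FR}, but it is essential for us that $\varepsilon$ may be arbitrarily small.

\begin{theorem}\label{gap}
For every $\varepsilon>0$ there exists $c\in(0,1)$ such that the following holds for all sufficiently large $d$. If $A\subset\R^d$ is compact and omits the distance $1$, and $B$ is a closed ball of radius $3$, then
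\[m\left(\left\{(x,y)\in(A\cap B)^2\colon\left||x-y|^2-1\right|\leq c\right\}\right)\leq\varepsilon^d\omega_d^2.\]
\end{theorem}

The second result is a substitute for the connectedness of a block. It says that Gaussian noise cannot carry a random pair of points across such a gap. By a \emph{normalised Gaussian} we mean a random vector $g\in\R^d$ with density
\[\gamma(x):=(d/2\pi)^{d/2}e^{-d|x|^2/2},\]
so that $|g|^2$ has mean $1$ and variance $2/d$.

\begin{theorem}\label{noise}
Fix $t,c\in(0,1)$. For each $d$ in an infinite set of integers, let $I$ be a random index taking finitely many values, $g$ a normalised Gaussian independent of $I$, $Y$ an arbitrary random vector in $\R^d$, and $h$ a normalised Gaussian independent of $(I,g,Y)$. Let $T_i\colon\R^d\to B(a_i,1)$ be Borel maps, where $a_i\in\R^d$, and put
\[X_s:=T_I\left(sg+\sqrt{1-s^2}\,h\right),\qquad D_s:=|X_s-Y|^2.\]
Suppose that $\Prob(|D_s-1|\leq c)\to0$ as $d\to\infty$ for each $s\in[0,t]$.
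\begin{enumerate}[(i)]
\item If $\Prob(D_0\leq1)\to0$, then $\Prob(D_t\leq1)\to0$.
\item If $Y\in B(a_I,1)$ almost surely and $\Prob(D_0>1)\to0$, then $\Prob(D_t>1)\to0$.
\end{enumerate}
\end{theorem}

The third result produces the sets which will play the part of blocks.

\begin{definition}
A \emph{cluster} is a Borel set $C\subset\R^d$ of positive measure which lies in a closed ball of radius $1$, and for which the set of far pairs in $C\times C$ has measure at most $m(C)^2/d$.
\end{definition}

\begin{proposition}\label{extract}
For every $\beta>0$ there exists $K>0$ such that the following holds for all sufficiently large $d$. Let $A\subset\R^d$ be compact and omit the distance $1$, let $W\geq6^{-d}\omega_d$, and let $f\colon\R^d\to[0,1/W]$ be a Borel function which vanishes outside $A$ and satisfies
\[\int f\leq1,\qquad\iint_{|x-y|\leq1}f(x)f(y)\,dx\,dy\geq\beta.\]
Then $\{f>0\}$ contains a cluster of measure at least $d^{-K}W$.
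\end{proposition}

These results are combined as follows. We divide a substantial part of $A$ into clusters of essentially maximal measure, and parametrise each cluster by a Gaussian vector. Theorem \ref{noise}(ii), applied to antipodal Gaussians, gives an isodiametric inequality for clusters. We then enlarge each cluster as in the transport proof of the Brunn--Minkowski inequality \cite{McC}. If $A$ is too dense, the enlarged clusters overlap with exponentially large multiplicity. Theorem \ref{noise}(i) shows that typical points of two overlapping clusters are near with probability bounded away from zero, and Proposition \ref{extract} then produces a cluster which is too large.

The three technical results are proved in \S\S\ref{s:gap}--\ref{s:extract} and Theorem \ref{main} in \S\ref{s:main}. Propositions \ref{transfer} and \ref{construct}, which are independent of the rest, are proved in \S\ref{s:transfer} and \S\ref{s:construct}.

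\section{Proof of Theorem \ref{gap}}\label{s:gap}

We first show that a pinned distance set typically fills most of a short interval. We then split the co-ordinates into two halves and add two such sets together, as in Steinhaus' theorem on sumsets. High frequencies are discarded using Plancherel's theorem, much as in \cite{Bour,Bukh,Mor}. For the low frequencies we use the Remez inequality (see \cite[\S5.1]{BE}): if $\Pi$ is a real polynomial of degree at most $k$, and $S$ is a subset of positive measure of a compact interval $J$, then
\begin{equation}\label{remez}\sup_J|\Pi|\leq\left(\frac{4m(J)}{m(S)}\right)^k\sup_S|\Pi|.\end{equation}

For a compact set $E\subset\R^n$ and $w\in\R^n$ put $\Delta(E,w):=\{|u-w|^2\colon u\in E\}$. Given $\ell>0$, call $r\in\R$ \emph{$\ell$-thin for $(E,w)$} if
\[m\left([r-\ell,r+\ell]\setminus\Delta(E,w)\right)\geq\ell/2.\]

\begin{lemma}\label{pinned}
For every $\eta>0$ there exists $\ell\in(0,1)$ such that for all sufficiently large $n$ and all compact $E\subseteq B(0,3)\subset\R^n$,
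\[m\left(\left\{(u,w)\in E\times B(0,3)\colon|u-w|^2\text{ is $\ell$-thin for }(E,w)\right\}\right)\leq\eta^n\omega_n^2.\]
\end{lemma}

\begin{proof}
Let $n\geq4$, and let $k\in\mathbb{N}$ and $\ell\in(0,1)$ be constants to be chosen. The image of Lebesgue measure on $E$ under $u\mapsto|u-w|^2$ has a density $\phi_w$ which vanishes outside $\Delta(E,w)$. Its Fourier transform is
\[\widehat{\phi_w}(\tau)=e^{-2\pi i\tau|w|^2}\int_Ee^{-2\pi i\tau|u|^2}e^{4\pi i\tau\langle u,w\rangle}du,\]
so Plancherel's theorem in the variable $w$ gives $\int|\widehat{\phi_w}(\tau)|^2dw=(2|\tau|)^{-n}m(E)$ for $\tau\neq0$. Define
\[P_w(\zeta):=\int_{|\tau|\leq n/\ell}\widehat{\phi_w}(\tau)e^{2\pi i\tau\zeta}d\tau,\qquad H(w):=\int_{|\tau|>n/\ell}|\widehat{\phi_w}(\tau)|\,d\tau.\]
Using the Cauchy--Schwarz inequality and the bound $n^{-n/2}\leq\omega_n$ we obtain
\begin{equation}\label{high}\int_{B(0,3)}H(w)\,dw\leq3^n\omega_n\int_{|\tau|>n/\ell}(2|\tau|)^{-n/2}d\tau\leq\frac8\ell\left(3\sqrt\ell\right)^n\omega_n^2.\end{equation}

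Fix $w$ with $H(w)<\infty$. By Fourier inversion $|\phi_w-P_w|\leq H(w)$ almost everywhere on $\R$. The function $P_w$ is entire, is real on the real axis, and satisfies
\[|P_w(\zeta)|\leq M:=\frac{2n}{\ell}e^{64\pi n}3^n\omega_n\qquad\text{when }|\operatorname{Im}\zeta|\leq32\ell.\]
Let $r$ be $\ell$-thin for $(E,w)$ and let $\Pi$ be the Taylor polynomial of $P_w$ at $r$ of degree $kn$. Cauchy's estimates give $|P_w-\Pi|\leq32^{-kn}M$ on $[r-\ell,r+\ell]$. On at least a quarter of this interval $\phi_w$ vanishes, and almost everywhere on that part $|\Pi|\leq H(w)+32^{-kn}M$. Since $P_w(r)=\Pi(r)$, it follows from \eqref{remez} that $|P_w(r)|\leq16^{kn}H(w)+2^{-kn}M$. Hence
\[\phi_w(r)\leq2\cdot16^{kn}H(w)+2^{-kn}M\]
for almost every $\ell$-thin $r$.

The measure to be estimated is the integral of $\phi_w(r)$ over $w\in B(0,3)$ and $\ell$-thin $r\in[0,36]$. By \eqref{high} it is at most
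\[\left(\frac{576}{\ell}\left(3\cdot16^k\sqrt\ell\right)^n+\frac{72n}{\ell}\left(9e^{64\pi}2^{-k}\right)^n\right)\omega_n^2.\]
To finish, choose $k$ so that $9e^{64\pi}2^{-k}\leq\eta/2$, and then $\ell$ so that $3\cdot16^k\sqrt\ell\leq\eta/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
We may assume that $A\subseteq B=B(0,3)$. Let $\eta\in(0,1)$ and let $c:=\ell$ be given by Lemma \ref{pinned}. Write $\R^d=\R^{n_1}\times\R^{n_2}$ with $n_1=\lfloor d/2\rfloor$ and $n_2=\lceil d/2\rceil$. For $x=(x_1,x_2)$ and $y=(y_1,y_2)$ in $A$ put $r_j:=|x_j-y_j|^2$ and
\[E_1:=\{u\colon(u,x_2)\in A\},\qquad E_2:=\{u'\colon(y_1,u')\in A\}.\]
The squared distance from $(u,x_2)$ to $(y_1,u')$ is $|u-y_1|^2+|u'-x_2|^2$. Since $A$ omits the distance $1$, the sets $\Delta(E_1,y_1)$ and $1-\Delta(E_2,x_2)$ are disjoint.

Suppose that $|r_1+r_2-1|\leq\ell$. Then the intervals of length $2\ell$ centred at $r_1$ and at $1-r_2$ share an interval of length at least $\ell$, and one of the two disjoint sets misses at least half of it. Thus either $r_1$ is $\ell$-thin for $(E_1,y_1)$, or $r_2$ is $\ell$-thin for $(E_2,x_2)$. Both alternatives are Borel conditions on $(x,y)$, because $A$ is compact.

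For fixed $(x_2,y_2)$, Lemma \ref{pinned} shows that the first alternative holds on a set of $(x_1,y_1)$ of measure at most $\eta^{n_1}\omega_{n_1}^2$. It therefore holds on a set of $(x,y)$ of measure at most $9^{n_2}\eta^{n_1}\omega_{n_1}^2\omega_{n_2}^2$. The second alternative is treated symmetrically. A product of two unit balls lies in a ball of radius $\sqrt2$, so $\omega_{n_1}\omega_{n_2}\leq2^{d/2}\omega_d$, and the total measure is at most $2\cdot18^d\eta^{\lfloor d/2\rfloor}\omega_d^2$. This is at most $\varepsilon^d\omega_d^2$ if $\eta$ is small enough in terms of $\varepsilon$.
\end{proof}

\section{Proof of Theorem \ref{noise}}

Call two normalised Gaussians $u,u'$ \emph{$r$-correlated} if $(u,u')$ has the same distribution as $(g,rg+\sqrt{1-r^2}\,h)$ with $g,h$ independent normalised Gaussians. We use E. Nelson's hypercontractive inequality \cite{Nel} in the following form.

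\begin{theorem}[Nelson]
If $u,u'$ are $r$-correlated, where $0\leq r\leq1$, and $p=1+r$, then for all Borel functions $F,G\geq0$,
\[\E[F(u)G(u')]\leq\left(\E[F(u)^p]\,\E[G(u')^p]\right)^{1/p}.\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{noise}]
Subtracting $a_I$ from $X_s$ and from $Y$, we may assume that $|X_s|\leq1$. Let $0\leq s<s'\leq t$, and put $r:=(s'-s)/(1-s)$ and $p:=1+r$. We claim that for all Borel functions $F,G\geq0$,
\begin{equation}\label{compare}\E[F(X_{s'})G(Y)]\leq\left(\E[F(X_s)^pG(Y)^p]\right)^{1/p}.\end{equation}

By Jensen's inequality it suffices to prove this conditionally on each event $I=i$. Put $F_0:=F\circ T_i$ and $G_0(g):=\E[G(Y)\mid I=i,\,g]$. Since $h$ is independent of $(I,g,Y)$, the left side is the expectation of the product of $F_0$ and $G_0$ evaluated at an $s'$-correlated pair. Such a pair may be written as
\[\sqrt s\,w+\sqrt{1-s}\,u,\qquad\sqrt s\,w+\sqrt{1-s}\,u',\]
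where $u,u'$ are $r$-correlated and $w$ is an independent normalised Gaussian. Apply Nelson's inequality conditionally on $w$, and then Jensen's inequality in $w$. The resulting bound is the $1/p$-th power of the expectation of $F_0^pG_0^p$ at the same pair, but with $u,u'$ now independent. That pair is $s$-correlated. Since $G_0(g)^p\leq\E[G(Y)^p\mid I=i,\,g]$, we obtain \eqref{compare}.

Divide $[0,t]$ into a number of steps, independent of $d$, for each of which $r\leq c/10$. It suffices to show that each of the two properties passes from $s$ to $s'$ across a single step. Fix $\lambda>0$, and let $\xi$ be a Gaussian vector with mean zero and identity covariance, independent of everything else.

(i) Put $F_\xi(x):=\exp(\sqrt{2\lambda}\langle\xi,x\rangle-2\lambda|x|^2)$. For every $q\geq1$ the parallelogram law gives
\[\E_\xi\left[F_\xi(x)^qF_\xi(y)^q\right]=\exp\left(-q\lambda|x-y|^2+q(q-1)\lambda|x+y|^2\right).\]
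Apply \eqref{compare} with $F=F_\xi$ and $G=F_\xi\one_{B(0,2)}$, and average over $\xi$ using Jensen's inequality. Since $|X_s+Y|\leq3$ whenever $|Y|\leq2$, we find that
\[\E\left[e^{-\lambda D_{s'}}\one_{\{|Y|\leq2\}}\right]\leq e^{9r\lambda}\left(\E\left[e^{-p\lambda D_s}\right]\right)^{1/p}.\]
If $D_{s'}\leq1$ then $|Y|\leq2$, and therefore
\[\Prob(D_{s'}\leq1)\leq e^{(1+9r)\lambda}\left(e^{-p\lambda(1+c)}+\Prob(D_s\leq1+c)\right)^{1/p}.\]
If $\Prob(D_s\leq1)\to0$, then by hypothesis also $\Prob(D_s\leq1+c)\to0$, so
\[\limsup_{d\to\infty}\Prob(D_{s'}\leq1)\leq e^{(9r-c)\lambda}\leq e^{-c\lambda/10}.\]
As $\lambda$ is arbitrary, the limit is zero.

(ii) Apply \eqref{compare} with $F(x)=\exp(\sqrt{2\lambda}\langle\xi,x\rangle)$ and $G=1/F$, and average over $\xi$ as before. Since now $D_s\leq4$, we obtain
\[\E\left[e^{\lambda D_{s'}}\right]\leq\left(\E\left[e^{p^2\lambda D_s}\right]\right)^{1/p}\leq\left(e^{p^2\lambda}+e^{4p^2\lambda}\,\Prob(D_s>1)\right)^{1/p}.\]
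If $\Prob(D_s>1)\to0$, then Markov's inequality gives $\limsup\Prob(D_{s'}>1+c)\leq e^{(r-c)\lambda}$ for every $\lambda$. Hence $\Prob(D_{s'}>1+c)\to0$, and by hypothesis $\Prob(D_{s'}>1)\to0$.
\end{proof}

\section{Proof of Proposition \ref{extract}}\label{s:extract}

For a Borel set $E$, let $\mathrm{near}(E)$ and $\mathrm{far}(E)$ denote the measures of the sets of near and of far pairs in $E\times E$.

We first replace $f$ by a set. Partition $\R^d$ into small congruent cubes, and in each cube $Q$ choose a Borel subset of $Q\cap\{f>0\}$ of measure $\int_QWf$. Let $E$ be the union of these subsets. As the cubes shrink, $\one_E\otimes\one_E$ converges to $Wf\otimes Wf$ in the weak-* topology, and all of these functions are supported in the compact set $A\times A$. We may therefore arrange that
\[m(E)\leq W,\qquad\mathrm{near}(E)\geq\beta W^2/2.\]

We next localise. Put $\deg(y):=m(E\cap B(y,1))$. By the Cauchy--Schwarz inequality,
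\[\int_E\int_{E\cap B(x,1)}\deg(y)\,dy\,dx=\int_E\deg(y)^2dy\geq\beta^2W^3/4.\]
Hence for some $x$ the inner integral is at least $\beta^2W^2/4$, and the set $E':=E\cap B(x,2)$ satisfies $\mathrm{near}(E')\geq\beta^2W^2/4$. Let $c$ be given by Theorem \ref{gap} with $\varepsilon=1/37$. Since $37^{-d}\omega_d^2\leq(36/37)^dW^2$, for large $d$ the pairs in $E'\times E'$ at distance at most $\sqrt{1-c}$ have measure at least $\beta^2W^2/8$.

We now cut $E'$ at random. This is the technique of locality-sensitive hashing \cite{IM}; for a similar use see \cite{Rot}. Let $\xi$ be a Gaussian vector with mean zero and identity covariance, and let $\vartheta$ be independent of $\xi$ and uniform in $[0,2\pi]$. By the Fourier series of the square wave, the function $x\mapsto\operatorname{sign}\cos(\langle\xi,x\rangle+\vartheta)$ takes equal values at two given points at distance $r$ with probability
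\[p(r)=\frac12+\frac4{\pi^2}\sum_{n\geq1\text{ odd}}\frac{e^{-n^2r^2/2}}{n^2}.\]
This is strictly decreasing in $r$ and does not depend on $d$. Put $p_0:=p(\sqrt{1-c})$ and $p_1:=p(1)<p_0$, and choose $k=O_\beta(\log d)$ such that $4dp_1^k\leq\beta^2p_0^k/16$. Taking $k$ independent functions of this kind divides $E'$, up to a null set, into $2^k$ cells $S$, and
\[\E\sum_S\left(m(S)^2-4d\,\mathrm{far}(S)\right)\geq\frac{\beta^2W^2}{8}p_0^k-4dp_1^kW^2\geq\frac{\beta^2W^2}{16}p_0^k.\]
Some cell of some such partition therefore satisfies $\mathrm{far}(S)\leq m(S)^2/4d$ and $m(S)\geq(\beta/4)(p_0/2)^{k/2}W$. By averaging, there is $x'\in S$ such that $C:=S\cap B(x',1)$ has measure at least $m(S)/2$. Then $\mathrm{far}(C)\leq m(C)^2/d$, so $C$ is a cluster, and $m(C)\geq d^{-K}W$ for a suitable $K=K(\beta)$. \qed

\section{Proof of Theorem \ref{main}}\label{s:main}

We shall use the following facts about optimal transport, which are due to Y. Brenier \cite{Bre} and R. McCann \cite{McC}.

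\begin{theorem}[Brenier, McCann]\label{brenier}
Let $C\subset\R^d$ be a bounded Borel set of positive measure. There is a convex function $\varphi\colon\R^d\to\R$ whose gradient maps the measure $\gamma(x)dx$ to the uniform probability measure on $C$. The distributional Hessian of $\varphi$ is a measure with values in the positive semidefinite matrices, and the density $H$ of its absolutely continuous part satisfies $\det H=m(C)\gamma$ almost everywhere.
\end{theorem}

We also recall Minkowski's determinant inequality, which states that $\det^{1/d}$ is concave and superadditive on positive semidefinite matrices.

Suppose for a contradiction that $1<\kappa<1+\sqrt2$ and that $\md>\kappa^{-d}$ for infinitely many $d$. All limits below are taken along these values of $d$. By averaging over translations and by inner regularity, for each such $d$ there is a compact set $A\subseteq B(0,d)$ which omits the distance $1$ and satisfies
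\begin{equation}\label{dense}m(A)\geq\kappa^{-d}m(B(0,d)).\end{equation}
Fix $t\in(0,1)$ so close to $1$ that
\[\kappa':=t+\sqrt2\,t^2>\kappa.\]

\subsection*{Step 1: clusters of maximal size}
For a Borel set $E\subseteq A$ let $V(E)\leq\omega_d$ be the supremum of the measures of the clusters contained in $E$. Every Borel subset of positive measure of a ball of radius $1/2$ is a cluster. If $m(E)\geq m(A)/2$, then averaging over the centre of such a ball gives
\[V(E)\geq\frac{2^{-d}\omega_d\,m(E)}{m(B(0,d+\frac12))}\geq\frac{(2\kappa)^{-d}\omega_d}{2\sqrt e}\geq5^{-d}\omega_d\]
for large $d$. Starting from $E=A$, remove from $E$ a cluster of measure at least $V(E)/2$, and repeat this for as long as $m(E)\geq m(A)/2$. The process terminates. The successive values of $V(E)$ are non-increasing and meet at most $3d$ of the intervals $(2^{-j-1}\omega_d,2^{-j}\omega_d]$. Hence for one of these intervals, say $(V/2,V]$, the clusters removed while $V(E)$ lay in that interval have total measure at least $m(A)/6d$.

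Call these disjoint clusters $C_1,\ldots,C_N$, and write $V=v^d\omega_d$. We have
\begin{equation}\label{sizes}\frac15\leq v\leq1,\qquad\frac V4\leq m(C_i)\leq V,\qquad NV\geq\frac{m(A)}{6d}.\end{equation}
All of the $C_i$ are contained in the set from which the first of them was removed, so
\begin{equation}\label{maximal}\text{every cluster contained in }C_1\cup\cdots\cup C_N\text{ has measure at most }V.\end{equation}

\subsection*{Step 2: Gaussian co-ordinates}
Let $T_i=\nabla\varphi_i$ and $H_i$ be given by Theorem \ref{brenier} for the set $C_i$. After a change on a null set, $T_i$ is a Borel map from $\R^d$ into $C_i$. With $h$ a normalised Gaussian, define
\[S_i(x):=\E\,T_i\left(tx+\sqrt{1-t^2}\,h\right).\]
The map $S_i$ is smooth, takes values in $B(0,d)$, has bounded derivative, and is the gradient of a convex function. Discarding the singular part of the Hessian of $\varphi_i$ shows that $DS_i(x)\geq t\,\E H_i(tx+\sqrt{1-t^2}\,h)$ as symmetric matrices. Applying Jensen's inequality first to $\det^{1/d}$ and then to the exponential function, we obtain
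\begin{align*}(\det DS_i(x))^{1/d}&\geq t\,m(C_i)^{1/d}\sqrt{d/2\pi}\;\E\exp\left(-\tfrac12\left|tx+\sqrt{1-t^2}\,h\right|^2\right)\\
&\geq t\,m(C_i)^{1/d}\sqrt{d/2\pi e}\;\exp\left(-\tfrac12t^2(|x|^2-1)\right).\end{align*}
Let $\mathcal{G}:=\{x\colon||x|^2-1|\leq d^{-1/4}\}$. A normalised Gaussian lies in $\mathcal{G}$ with probability $1-o(1)$. By \eqref{stirling} and \eqref{sizes} we have, uniformly in $i$ and in $x\in\mathcal{G}$,
\begin{equation}\label{det}(\det DS_i(x))^{1/d}\geq tv-o(1),\qquad\gamma(x)=e^{o(d)}\omega_d^{-1}.\end{equation}

Let $I$ be uniformly distributed in $\{1,\ldots,N\}$ and let $g$ be an independent normalised Gaussian. We shall make two different choices of a second pair $(J,g')$ which has the same distribution as $(I,g)$ but is not independent of it. In each case we take $h,h'$ to be normalised Gaussians independent of one another and of $(I,g,J,g')$, and we write
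\[X_s:=T_I\left(sg+\sqrt{1-s^2}\,h\right),\qquad Y_s:=T_J\left(sg'+\sqrt{1-s^2}\,h'\right).\]
The next lemma verifies the hypothesis of Theorem \ref{noise} for all of the pairs to which we shall apply it.

\begin{lemma}\label{pairs}
There exists $c\in(0,1)$, depending only on $t$, such that for every such choice of $(J,g')$ and all $s,s'\in[0,t]$,
\[\Prob\left(\left||X_s-Y_{s'}|^2-1\right|\leq c\right)\to0.\]
\end{lemma}

\begin{proof}
Let $c$ be given by Theorem \ref{gap} with $\varepsilon=(1-t^2)/200$. Write $X_s=T_I(u)$ and $Y_{s'}=T_J(u')$, where $u$ and $u'$ are the arguments displayed above. Each of $u,u'$ is a normalised Gaussian, so the event $\Omega:=\{|u|^2\leq2,\ |u'|^2\leq2\}$ has probability $1-o(1)$.

Conditionally on $(I,g,J,g')$, the vectors $u$ and $u'$ are independent, and on the ball $\{|x|^2\leq2\}$ their densities are at most $e^d(1-t^2)^{-d/2}\gamma$. The conditional distribution of $(X_s,Y_{s'})$, restricted to $\Omega$, is therefore carried by $C_I\times C_J$ and has density at most
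\[\frac{e^{2d}(1-t^2)^{-d}}{m(C_I)m(C_J)}\leq16\left(\frac{25e^2}{1-t^2}\right)^d\omega_d^{-2}.\]
The pairs in $C_I\times C_J$ with squared distance at most $1+c$ have both of their points in a single ball of radius $3$. By Theorem \ref{gap} the required probability is at most $16(e^2/8)^d+o(1)$, which tends to zero.
\end{proof}

\subsection*{Step 3: an isodiametric inequality}
Put $\Sigma:=\E|X_t-S_I(g)|^2$. We claim that
\begin{equation}\label{iso}\Sigma\leq\tfrac12-2t^2v^2+o(1).\end{equation}
To prove this, take $(J,g'):=(I,-g)$. Given $I$, the points $X_0$ and $Y_t$ are independent and uniformly distributed in the cluster $C_I$, so they are far with probability at most $1/d$. By Theorem \ref{noise}(ii) with $Y=Y_t$, the points $X_t$ and $Y_t$ are far with probability $o(1)$. Their distance never exceeds $2$, so $\E|X_t-Y_t|^2\leq1+o(1)$.

Given $(I,g)$, the points $X_t$ and $Y_t$ are independent with means $S_I(g)$ and $S_I(-g)$. Hence
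\[\E|X_t-Y_t|^2=2\Sigma+\E|S_I(g)-S_I(-g)|^2.\]
Gaussian integration by parts, the inequality of arithmetic and geometric means, and \eqref{det} give
\[\E\langle S_I(g)-S_I(-g),g\rangle=2\,\E\langle S_I(g),g\rangle=\frac2d\,\E\operatorname{tr}DS_I(g)\geq2tv-o(1).\]
Since $\E|g|^2=1$, the Cauchy--Schwarz inequality yields $\E|S_I(g)-S_I(-g)|^2\geq4t^2v^2-o(1)$, and \eqref{iso} follows.

\subsection*{Step 4: the enlarged clusters overlap}
Define
\[\rho:=\sqrt2\,t^2v,\qquad Z:=S_I(g)+\rho g.\]
The map $x\mapsto S_i(x)+\rho x$ is the gradient of a smooth uniformly convex function, and is therefore a diffeomorphism of $\R^d$. So conditionally on $I=i$, the point $Z$ has a positive density $q_i$ which satisfies
\[q_i(S_i(x)+\rho x)=\frac{\gamma(x)}{\det(DS_i(x)+\rho\,\mathrm{Id})}.\]
For $x\in\mathcal{G}$, Minkowski's inequality and \eqref{det} show that the $d$-th root of the denominator is at least $tv+\rho-o(1)=\kappa'v-o(1)$. Thus with probability $1-o(1)$,
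\begin{equation}\label{upper}q_I(Z)\leq\frac{e^{o(d)}}{(\kappa')^dV}.\end{equation}

Put $q:=\sum_iq_i$, so that $Z$ has density $q/N$. When $g\in\mathcal{G}$ we have $Z\in B(0,d+2)$, and this ball has measure at most $e^2m(B(0,d))$. The part of it on which $q/N<1/(d\,m(B(0,d)))$ therefore contains $Z$ with probability at most $e^2/d$. Using \eqref{dense} and \eqref{sizes}, we deduce that with probability $1-o(1)$,
\begin{equation}\label{lower}q(Z)\geq\frac{N}{d\,m(B(0,d))}\geq\frac{1}{6d^2\kappa^dV}.\end{equation}
The conditional probability that $I=i$ given $Z=z$ is $\pi_i(z):=q_i(z)/q(z)$. Let $\theta:=\frac12\log(\kappa'/\kappa)>0$. Combining \eqref{upper} and \eqref{lower} gives
\begin{equation}\label{overlap}\Prob\left(\pi_I(Z)\leq e^{-\theta d}\right)\to1.\end{equation}

\subsection*{Step 5: overlapping clusters are near}
We now take $(J,g')$ to be a conditionally independent copy of $(I,g)$ given $Z$. Since $X_t-S_I(g)$ has mean zero given $(I,g)$, the inequality \eqref{iso} implies that
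\[\E|X_t-Z|^2=\Sigma+\rho^2\leq\tfrac12-2t^2(1-t^2)v^2+o(1).\]
Given $Z$, the points $X_t$ and $Y_t$ are independent and identically distributed. Consequently
\[\E|X_t-Y_t|^2=2\,\E\big|X_t-\E[X_t\mid Z]\big|^2\leq2\,\E|X_t-Z|^2\leq1-\tfrac4{25}t^2(1-t^2)+o(1).\]
By Markov's inequality, the probability that $X_t$ and $Y_t$ are near is bounded away from zero.

Suppose that $\Prob(|X_0-Y_0|\leq1)\to0$. Applying Theorem \ref{noise}(i) to the family $(Y_s)$, with $X_0$ as the fixed point, gives $\Prob(|X_0-Y_t|\leq1)\to0$. Applying it again to the family $(X_s)$, with $Y_t$ as the fixed point, gives $\Prob(|X_t-Y_t|\leq1)\to0$. This contradicts the previous paragraph. Hence there is $\beta>0$ such that for infinitely many of our values of $d$,
\begin{equation}\label{near}\Prob(|X_0-Y_0|\leq1)\geq2\beta.\end{equation}

\subsection*{Step 6: conclusion}
For $z\in\R^d$ define
\[f_z:=\sum_{i\colon\pi_i(z)\leq e^{-\theta d}}\frac{\pi_i(z)}{m(C_i)}\one_{C_i}.\]
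Then $\int f_z\leq1$. Since the $C_i$ are disjoint, we also have $f_z\leq1/W$, where $W:=e^{\theta d}V/4$. Given $Z=z$, the points $X_0=T_I(h)$ and $Y_0=T_J(h')$ are independent and have common density $\sum_i\pi_i(z)\one_{C_i}/m(C_i)$. It follows from \eqref{overlap} and \eqref{near} that for arbitrarily large $d$,
\[\E\iint_{|x-y|\leq1}f_Z(x)f_Z(y)\,dx\,dy\geq\Prob(|X_0-Y_0|\leq1)-2\,\Prob\left(\pi_I(Z)>e^{-\theta d}\right)\geq\beta.\]
For such $d$, choose $z$ for which the double integral is at least $\beta$. We have $W\geq6^{-d}\omega_d$ when $d$ is large, so Proposition \ref{extract} applies to $f_z$. It gives a cluster contained in $C_1\cup\cdots\cup C_N$ of measure at least $d^{-K}e^{\theta d}V/4$. For large $d$ this exceeds $V$, which contradicts \eqref{maximal}. The theorem is proved. \qed

\section{Proof of Proposition \ref{transfer}}\label{s:transfer}

In this section $d\geq5$ is fixed. Let $\sigma$ be the rotation-invariant probability measure on the unit sphere $S^{d-1}$, and let $\sigma_N$ be the uniform probability measure on the finite set $S^{d-1}\cap N^{-1}\Z^d$. We need two facts from the theory of sums of squares.
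\begin{enumerate}[(a)]
\item As $N\to\infty$ we have $\sigma_N\to\sigma$ weakly \cite{Pom}. In particular $\hat\sigma_N\to\hat\sigma$ uniformly on bounded sets.
\item For every $\eta>0$ there exist an integer $q\geq2$ and $K>0$ such that, for all large $N$, we have $|\hat\sigma_N(\xi)|\leq\eta$ whenever $\operatorname{dist}(\xi,(N/q)\Z^d)>K$. This is Magyar's estimate \cite{Mag}; it also follows from the approximation formula of \cite{MSW}.
\end{enumerate}
For measurable $f\colon\R^d\to[0,1]$ with bounded support, put
\[U(f):=\iint f(x)f(x+y)\,d\sigma(y)\,dx=\int|\hat f(\xi)|^2\hat\sigma(\xi)\,d\xi.\]
As in \cite[\S5]{Mor}, the functional $U$ is weak-* continuous on the functions supported in a fixed bounded set. Indeed, weak-* convergence implies bounded pointwise convergence of the Fourier transforms, and large frequencies contribute uniformly little because $\hat\sigma$ vanishes at infinity.

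Suppose that $\Q^d$ is partitioned into $k$ sets which omit the distance $1$, and fix $L\in\mathbb{N}$. Let $\eta\in(0,1)$, take $q$ and $K$ from (b), and enlarge $K$ so that $|\hat\sigma|\leq\eta$ outside $B(0,K)$. Put $n:=\lceil1/\eta\rceil$ and $M:=q^nN_0$, where $N_0>2K$ is a large integer. One of the $k$ sets meets $[0,L)^d\cap M^{-1}\Z^d$ in a set $P$ of at least $(LM)^d/k$ points. The function
\[F(\xi):=M^{-d}\sum_{x\in P}e^{-2\pi i\langle x,\xi\rangle}\]
is defined on the torus $\mathbb{T}:=\R^d/M\Z^d$ and satisfies $\int_{\mathbb{T}}|F|^2\leq L^d$. The subsets $\Omega_j:=B(0,K)+q^{-j}M\Z^d$ of $\mathbb{T}$ increase for $0\leq j\leq n$, so there is $j<n$ such that $\int_{\Omega_{j+1}\setminus\Omega_j}|F|^2\leq\eta L^d$.

Let $N:=q^{-j}M\geq N_0$. Since $P$ omits the distance $1$, we have $\int_{\mathbb{T}}|F|^2\hat\sigma_N=0$. By (b), the part of this integral outside $\Omega_{j+1}$ has modulus at most $\eta L^d$. The function $\hat\sigma_N$ is $N\Z^d$-periodic, so the part over $\Omega_j$ gives
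\begin{equation}\label{major}\left|\int_{B(0,K)}G\,\hat\sigma_N\right|\leq2\eta L^d,\qquad\text{where }G(\xi):=\sum_{b\in N\Z^d/M\Z^d}|F(\xi+b)|^2.\end{equation}
Note also that $\int_{B(0,K)}G\leq L^d$.

Choose a coset $\Lambda$ of $N^{-1}\Z^d$ in $M^{-1}\Z^d$ uniformly at random, and put
\[E:=(P\cap\Lambda)+[0,1/N)^d\subseteq[0,L+1]^d.\]
Then $m(E)\leq L^d$ and $\E\,m(E)\geq L^d/k$. Let $\psi$ be the Fourier transform of $\one_{[0,1)^d}$. Expanding the squares shows that
\[\E\big|\widehat{\one_E}(\xi)\big|^2=\frac{|\psi(\xi/N)|^2}{(MN)^d}\sum_{\substack{x,y\in P\\x-y\in N^{-1}\Z^d}}e^{-2\pi i\langle x-y,\xi\rangle}=|\psi(\xi/N)|^2G(\xi).\]
By (a), if $N_0$ is large enough then $|\psi(\xi/N)|^2\hat\sigma(\xi)$ is within $\eta$ of $\hat\sigma_N(\xi)$ on $B(0,K)$. The frequencies outside $B(0,K)$ contribute at most $\eta L^d$ to $U(\one_E)$. So \eqref{major} gives $\E\,U(\one_E)\leq4\eta L^d$, and some choice of $\Lambda$ satisfies
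\[m(E)-\eta^{-1/2}U(\one_E)\geq\left(1/k-4\sqrt\eta\right)L^d.\]
For this choice $m(E)\geq(1/k-4\sqrt\eta)L^d$ and $U(\one_E)\leq5\sqrt\eta\,L^d$.

Let $\eta\to0$ and pass to a weak-* limit. We obtain $f\colon\R^d\to[0,1]$, supported in $[0,L+1]^d$, with $\int f\geq L^d/k$ and $U(f)=0$. Let $A$ be the set of Lebesgue density points of $\{f>0\}$, so that $m(A)\geq L^d/k$ and $U(\one_A)=0$. If two points of $A$ differed by a unit vector $y_0$, then the continuous function $y\mapsto m(A\cap(A-y))$ would be positive at $y_0$, and $U(\one_A)$ would be positive. Thus $A$ omits the distance $1$, and hence so does $A+(L+3)\Z^d$. This proves that $\md\geq k^{-1}(L/(L+3))^d$, and the proposition follows on letting $L\to\infty$. \qed

\section{Proof of Proposition \ref{construct}}\label{s:construct}

Put $R:=3\sqrt3/4$, $a:=\frac12(1-1/d)$ and $N:=\lceil10^d/(2\omega_dR^d)\rceil$. Choose $N$ independent uniformly distributed points in the torus $\R^d/10\Z^d$, and let $\mathcal{P}\subset\R^d$ be the corresponding periodic set. For $p\in\mathcal{P}$ define
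\[C_p:=\left\{p+x\colon|x|\leq a\text{ and }\left|p'-p-\tfrac32x\right|\geq R\text{ for all }p'\in\mathcal{P}\setminus\{p\}\right\},\]
and let $A$ be the union of these cells.

Each cell has diameter at most $1-1/d$. Let $p+x\in C_p$ and $p'+x'\in C_{p'}$, where $w:=p'-p\neq0$. Expanding the inequalities $|w-\frac32x|^2\geq R^2$ and $|w+\frac32x'|^2\geq R^2$ shows that each of $\langle w,x\rangle$ and $-\langle w,x'\rangle$ is at most $\frac13(|w|^2+\frac94a^2-R^2)$. Therefore
\[\langle w,w+x'-x\rangle\geq\frac{|w|^2}3+\frac23\left(R^2-\frac94a^2\right)\geq\frac{|w|^2}3+\frac34\left(1+\frac1{2d}\right)\geq|w|\sqrt{1+\frac1{2d}},\]
the last step being the inequality of arithmetic and geometric means. Distinct cells are thus at distance at least $1+1/(5d)$ from one another. It follows that the open $1/(10d)$-neighbourhood $A^+$ of $A$ omits the distance $1$.

Fix $x$ with $|x|\leq a$, and one of the $N$ random points $p$. The translates of $p$ by nonzero vectors of $10\Z^d$ cannot exclude $p+x$ from $C_p$. Each of the other $N-1$ random points, together with its translates, excludes it with probability $\omega_dR^d/10^d$. Hence $p+x\in C_p$ with probability at least $1/2$. Since the cells are disjoint, for some choice of $\mathcal{P}$ the density $\delta$ of $A$ satisfies
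\[\delta\geq\frac{N\omega_da^d}{2\cdot10^d}\geq\frac14\left(\frac aR\right)^d\geq\frac1{16}\left(\frac{3\sqrt3}2\right)^{-d}.\]

Finally, choose $e^{O(d\log d)}$ points of the torus whose open $1/(10d)$-neighbourhoods cover it. A given point is missed by $n$ independent uniformly random translates of $A$ with probability $(1-\delta)^n$. So for some $n=O(\delta^{-1}d\log d)$ there are $n$ translates of $A$ which cover all of the chosen points. The corresponding translates of $A^+$ cover $\R^d$. \qed

\end{document}
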